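# Ginibre statistics of all orders at the spectral edge of open quantum graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The quantum map of an open graph is a fixed non-unitary matrix multiplied by a diagonal matrix of bond phases. Gutkin and Osipov obtained its edge density and form factor semiclassically, and conjectured that higher correlations are universal too. We prove this conjecture, as convergence of the whole local eigenvalue process, for graphs of bounded degree with exponential mixing and few short interfering paths. The limit is the Ginibre edge process, and the graph enters only through the position of the edge and one scale. Ramanujan graphs give explicit examples.

The Bohigas–Giannoni–Schmit conjecture [1] relates the spectra of closed chaotic systems to random matrices, and quantum graphs [2] are its simplest testing ground. If waves are absorbed at a finite rate, the eigenvalues of the quantum map spread over a region of the complex plane. Gutkin and Osipov [3] summed pairs of periodic orbits and concluded that, at the boundary of this region, the density and the form factor are those of the Ginibre ensemble. They left higher correlations as a conjecture.

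Ginibre edge statistics [4] have since been proved for dense matrices with independent entries [5] and for their deformations [6]. For sparse non-Hermitian matrices, bulk universality is known when the degree grows as a power of the dimension [7]. At bounded degree, recent work gives the limiting density or the position of the edge for random digraphs [8], and local universality for random regular graphs in the Hermitian setting [9]. For closed random quantum graphs, the mesoscopic variance has been computed [10]. We know of no earlier proof of local Ginibre statistics on a deterministic graph of bounded degree.

We consider $U=S\Lambda$ on a graph with $N$ directed bonds. The scattering matrix $S$ is fixed, and $\Lambda=\mathrm{diag}(e^{i\phi_a})$ has independent uniform phases. By Weyl's equidistribution theorem, this describes the average over the wave number for an individual directed graph with rationally independent lengths. On an undirected graph it describes the average over the wave number and the magnetic fluxes.

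As in [3], we rescale $S$ so that the classical map $F_{ab}=|S_{ab}|^2$ has Perron eigenvalue $1$. Its right and left Perron vectors $\chi,\bar\chi$ satisfy $(\bar\chi,\chi)=N$, and $\mathcal X,\bar{\mathcal X}$ are the corresponding diagonal matrices. The Markov chain $P_{ab}=F_{ab}\chi_b/\chi_a$ has stationary law $\pi_a/N$, where $\pi_a=\bar\chi_a\chi_a$. Write $P(\gamma)$ for the probability of a path $\gamma$, with trivial paths allowed, and put

$$\psi_a^2=\sum_{\gamma\neq\gamma'}P(\gamma)P(\gamma').\tag{1}$$

The sum runs over pairs of paths of length at most $t_0=\lceil\log^2N\rceil$ with the same first bond and the same last bond, one of these two bonds being $a$.

***Main result.*** *Assume the following, with positive constants $c,C,c_0$ independent of $N$.*

*(i) Bounded degree: each row and column of $S$ has at most $C$ nonzero entries. Their moduli, and all $\chi_a,\bar\chi_a$, lie in $[c,C]$.*

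*(ii) Mixing: $|P^n_{ab}-\pi_b/N|\le Ce^{-cn}$ for all $n,a,b$.*

*(iii) Strong non-unitarity: $\mu_N=N^{-1}\mathrm{Tr}[(S\mathcal XS^*\bar{\mathcal X})^2-(\mathcal X\bar{\mathcal X})^2]\to\mu>0$.*

*(iv) Few interfering paths: $\max_a\psi_a^2\le N^{-c_0}$ and $\sum_a\psi_a^2\le N^{1/2-c_0}$.*

*Let $z_k$ be the eigenvalues of $U$. Then, in distribution for the vague topology,*

$$\sum_k\delta_{\sqrt{N/\mu}\,(z_k-1)}\ \Longrightarrow\ \mathrm{Gin},\tag{2}$$

*where $\mathrm{Gin}$ is the determinantal process with kernel*

$$\frac1{2\pi}\,e^{\zeta\bar\zeta'-|\zeta|^2/2-|\zeta'|^2/2}\,\mathrm{erfc}\Big(\frac{\zeta+\bar\zeta'}{\sqrt2}\Big).$$

We add four comments.

1) The theorem gives the joint laws of all local eigenvalue counts, including gap probabilities. By rotation invariance it holds at every point of the unit circle.

2) In the normalization of [3], the limiting process has radial density $\mu^{-1}[2-\mathrm{erfc}(s\sqrt{2/\mu})]$ at $|z|=1-s/\sqrt N$. This confirms the parameter $\mu$ found there. The argument of erfc is twice the one printed in eq. (1) of [3].

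3) As noted in [3], inversion exchanges the two edges. So (2) also describes the inner edge whenever the rescaled $S^{-1}$ satisfies (i)–(iv).

4) Our hypotheses are stronger than those of the semiclassical argument, which allows a slowly closing gap and has no analogue of (i) or (iv). Graphs with cycles of bounded length, such as de Bruijn graphs, are not covered. We do not claim convergence of moments or of the form factor, which can be affected by rare outliers.

***Examples.*** Fix a prime $p\equiv1\pmod4$. Let $q\equiv1\pmod4$ run over the primes modulo which $p$ is a square. The Lubotzky–Phillips–Sarnak graph [11] is a non-bipartite $(p+1)$-regular Ramanujan Cayley graph with $N\asymp q^3$ bonds. We allow every transition except backscattering.

*(A) Equal transition probabilities.* Let the nonzero entries of $S$ have modulus $p^{-1/2}$ and arbitrary phases, subject to (iii). The connectivity matrix, for instance, has $\mu=(p-1)^2/p$. Here $P$ is the non-backtracking walk, and (ii) holds with the bound $C(n+1)p^{-n/2}$ [12].

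For (iv) we use the usual counting argument [11, 13]. Closed non-backtracking walks of length $r\ge1$ at a vertex inject into the integer solutions of
$$x_0^2+4q^2(x_1^2+x_2^2+x_3^2)=p^r,\qquad (x_1,x_2,x_3)\ne0.$$
Thus $p^r\ge4q^2$, and $x_0$ lies in at most two classes modulo $q^2$. An integer $n$ has $n^{1/2+o(1)}$ representations, at most, as a sum of three squares. For $r\le C\log N$, the number $f_r$ of such walks therefore obeys
$$p^{-r}f_r\le N^{o(1)}p^{-r}(1+p^{r/2}q^{-2})\,p^{r/2}q^{-1}\le N^{-2/3+o(1)}.$$

A pair in (1) with lengths $n,n'$ reduces to one such walk, and each walk arises from $O(p^{(n+n'-r)/2})$ pairs. Paths longer than $C\log N$ contribute $N^{-1+o(1)}$ by (ii). Hence $\psi_a^2\le N^{-2/3+o(1)}$, which gives (iv).

*(B) Damped graphs.* Multiply each transition probability in (A) by a fixed factor within $\epsilon_0$ of $1$ that depends only on the generators labelling the two bonds. The Perron vectors then depend only on the label, so (i) holds. For small $\epsilon_0$, condition (ii) survives by perturbation in operator norm. The bound on $\psi_a^2$ changes by a factor $N^{O(\epsilon_0)}$, so (iv) survives too.

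***Derivation of eq. (2).*** We move the bond variables from the origin towards their circles. Along this motion two traces are almost conserved, and they give the position and the scale of the edge. The last small part of the motion is replaced by a Gaussian matrix, and the Gaussian problem is solved directly.

Resolvent flows [14] and the removal of graph neighbourhoods [15] are familiar from Hermitian problems. Step 5 adapts the Schur and Kac–Rice methods of [16] and a duality of the type in [17]. Step 6 uses an equation akin to the $T$-equation of [18], and Step 7 uses the sampling argument of [19].

***1. Notation.*** We may assume $c_0\le1/4$. Fix $0<\delta\ll\epsilon\ll1$, and choose $T\in[N^\epsilon,2N^\epsilon)$ so that $T/\sqrt N$ is a power of $1/2$. We use these conventions.

- $A\lesssim B$ means $A\le N^{C\delta}B$, with $C$ independent of $\delta$ and $\epsilon$.
- "W.h.p." means that the failure probability decays faster than every power of $N$.
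- $\|\cdot\|$ is the operator or Euclidean norm, and $\|\cdot\|_p$ is the Schatten norm.
- $G$ is a matrix of independent standard complex Gaussians.

Put $\hat S=\bar{\mathcal X}^{1/2}S\mathcal X^{1/2}$ and regard $\pi$ as a diagonal matrix. Then $|\hat S_{ab}|^2=\pi_aP_{ab}$, and $U$ is similar to $\hat S\pi^{-1/2}\Lambda$. The matrix $\hat S\hat S^*-\pi$ has zero diagonal, and $\|\hat S\hat S^*-\pi\|_2^2=N\mu_N$. We write $z=1+\zeta/\sqrt N$, with $|\zeta|\le T$, and $S_z=\hat S/z$.

A *state* is a diagonal matrix $Z$ with independent rotation-invariant entries such that $\omega=1-\pi|Z|^2\ge0$. Define
$$X=(1-S_zZ)^{-1},\qquad R=XS_z,\qquad D=S_zS_z^*-\pi.$$
Since $X=1+RZ$,

$$\begin{aligned}H&:=XDX^*=R\omega R^*-\pi-RZ\pi-\pi Z^*R^*,\\ \tilde H&:=R^*\omega R-\pi-\pi ZR-R^*Z^*\pi .\end{aligned}\tag{3}$$

Transposing $S$ preserves (i)–(iv), transposes $R$, and turns $H$ into the complex conjugate of $\tilde H$. Every estimate below therefore has a mirror image. If the superscript $\circ$ refers to $Z-Z'$, then

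$$X=(1+RZ')X^\circ,\qquad X^\circ=(1-R^\circ Z')X.\tag{4}$$

Let $\Theta=\sum_{n=0}^{t_0}P^n$. Its row and column sums are $\lesssim1$, and $(\Theta^2)_{ab}\lesssim\Theta_{ab}+1/N$. Let $M_{kl}=1$ if $k\ne l$ have a common successor, and $M_{kl}=0$ otherwise.

Suppose $u,v$ are reached from $a$ by paths $\gamma_u,\gamma_v$ of length at most $n\le\log N$. Prepending these paths, and appending the common successor where $M$ occurs, produces pairs counted in (1). The cost is a factor $e^{Cn}$. Pairs that become too long contribute $\lesssim1/N\lesssim\psi_a^2$. Hence

$$(\Theta M\Theta^T)_{uv},\quad(\Theta\Theta^T)_{uv},\quad(P\Theta)_{uv}\ \lesssim\ e^{Cn}\psi_a^2.\tag{5}$$

The first bound always holds. The second holds if neither path is an initial part of the other. The third holds unless $\gamma_u$ is a proper initial part of $\gamma_v$.

For $n$ at most a small multiple of $\log N$, condition (iv) also forces distinct paths from $a$ to have distinct ends. The ends of the paths of length $n$ form the *forward sphere* of $a$, and backward spheres are defined likewise. Unless stated otherwise, the radius is $\ell=\lfloor\delta\log N\rfloor$. A sphere then has $\lesssim1$ elements, and $P^\ell_{ak}\gtrsim1$ on the forward sphere of $a$.

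***2. Entries of the resolvent.*** In this step $X$ and $R$ are defined with $Z+\sqrt\tau G$ in place of $Z$, where $0\le\tau\le1/N$. Let $\mathcal W$ be the event on which $R$ exists and

- $|R_{kk'}|\le N^{-c_0/4}$ whenever $k,k'$ lie on a common sphere, including $k=k'$;
- every row and column of $\sqrt\tau R$ has norm at most $N^{-1/8}$.

**Lemma 1.** *Let $x=Xv$, with $v$ independent of $(Z,G)$. W.h.p. on $\mathcal W$,*
$$\sqrt\tau\,|(Gx)_a|\lesssim\sqrt\tau\,\|x\|,\qquad|x_a|^2\lesssim(\Theta|v|^2)_a+\|x\|^2/N.$$

*Proof.* Let $g$ be row $a$ of $\sqrt\tau G$, and let $\circ$ denote its removal. With $t=gR^\circ_{\cdot a}$, eq. (4) gives
$$R^\circ_{\cdot a}=(1-t)R_{\cdot a},\qquad gx=\frac{gx^\circ}{1-t},\qquad x^\circ=x-R^\circ_{\cdot a}\,gx.$$
By independence, w.h.p. $|t|\le\sqrt\tau\|R^\circ_{\cdot a}\|\log N$ and $|gx^\circ|\le\sqrt\tau\|x^\circ\|\log N$. On $\mathcal W$ the first inequality forces $t=o(1)$. The second then gives $|gx|\le3\sqrt\tau\|x\|\log N$.

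Now let $\partial$ be the forward sphere of $a$, and put $\tilde v=v+\sqrt\tau S_zGx$. Iterating $x=\tilde v+S_zZx$ gives
$$x_a=\sum_{n<\ell}((S_zZ)^n\tilde v)_a+\sum_{k\in\partial}\alpha_kZ_kx_k .$$
Here $|\alpha_kZ_k|^2\le CP^\ell_{ak}$, and $\alpha_k$ does not involve the phases on $\partial$. For any $x^\circ$ independent of these phases, Hoeffding's inequality gives, w.h.p.,

$$|x_a|^2\le C\log^2N\,\big[(P^\ell|x|^2)_a+\|x_\partial-x^\circ_\partial\|^2\big]+N^{C\delta}\big[(\Theta|v|^2)_a+\tau\|x\|^2\big].\tag{6}$$

Take $x^\circ$ to be $x$ with $Z$ set to zero on $\partial$. By (4), $x_\partial=(1+R_{\partial\partial}Z_\partial)x^\circ_\partial$. So on $\mathcal W$ the second term of (6) is absorbed by the first. Iterating $O(1/\delta)$ times reaches a power $P^n$ with entries at most $C/N$, and costs only a power of $\log N$. ∎

***3. The non-unitarity defect.*** Now let $\tau=0$. Suppose $\omega$ is deterministic, with entries in $[w/2,w]$, where $T/\sqrt N\le w\le1$. Put
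$$m=Nw,\qquad\rho=\sqrt N\,w\ge T,\qquad\eta=\frac{1+|\zeta|}T,\qquad\Pi_{ab}=(P\Theta)_{ab}+\frac1m .$$
We restrict $\zeta$ to $|\zeta|\le T^{1-\kappa/11}$, with $\kappa>0$ fixed in Step 4, and take $\delta\ll\epsilon\kappa^2$.

Let $\mathcal H=\omega^{1/2}H\omega^{1/2}$ and $\mathcal T_p=\mathrm{Tr}\,\mathcal H^p$, with mirror images $\tilde{\mathcal T}_p$. Note that $\tilde{\mathcal T}_1=\mathcal T_1$. Let $\mathcal W'$ be the part of $\mathcal W$ on which
$$|H_{aa}|,|\tilde H_{aa}|\le1\ \text{ for all }a,\qquad|\mathcal T_1|\le3\sqrt N(1+|\zeta|),\qquad\mathcal T_2,\tilde{\mathcal T}_2\le(\mu+1)N.$$
Write $\langle\cdot\rangle$ for the norm of $\ell^2(\pi/N)$, and put $\hat\psi=(\Theta+\Theta^T)\psi+\langle\psi\rangle$. This vector obeys (iv) up to logarithms.

**Lemma 2.** *There is $c_1\in(0,1]$, independent of $\epsilon,\delta,\kappa$, such that w.h.p. on $\mathcal W'$:*

*(a) $\|\omega^{1/2}R_{\cdot a}\|\le C$ and $|R_{ab}|^2\lesssim\Pi_{ab}$;*

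*(b) $\|\omega^{1/2}H_{\cdot a}\|^2\lesssim1/w$;*

*(c) $|H_{aa}|\lesssim\hat\psi_a+(1+|\zeta|)/\rho\lesssim\eta$;*

*(d) $|H_{ab}|^2\lesssim(\Theta M\Theta^T)_{ab}+\eta^2$;*

*(e) $|(H\omega R)_{aa}|^2\lesssim\eta^{c_1}/w$.*

*Proof.* (a) The norm bound follows from (3). The entry bound is Lemma 1 with $v=S_ze_b$.

(b) Apply (6) with $x=H_{\cdot b}$, $v=DX^*e_b$ and $x^\circ=H^\circ_{\cdot b}$. With $E=1+R_{\partial\partial}Z_\partial$, eq. (4) gives
$$H_{\partial b}=E\big(H^\circ_{\partial b}+H^\circ_{\partial\partial}(R_{b\partial}Z_\partial)^*\big),\qquad H_{\partial\partial}=EH^\circ_{\partial\partial}E^*.$$
So the only new error is $C\|H_{\partial\partial}\|^2\|R_{b\partial}\|^2$. Let $\eta_1$ be the maximum of $|z-1|$ and of $|H_{kk'}|$ over forward spheres. By (3), $\eta_1\le C$. We have $|D_{kl}|^2\le C(M_{kl}+\eta_1^2\delta_{kl})$. Using (a) and iterating (6), we get

$$|H_{ab}|^2\lesssim(\Theta(M+\eta_1^2I)\Theta^T)_{ab}+1/m+\|H_{\cdot b}\|^2/N.\tag{7}$$

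Sum over $b$ and use $H=H^*$ and $\|H\|_2^2\le CN/w^2$. This gives $\|H_{\cdot a}\|^2\lesssim w^{-2}$, which is (b). Since $M\le CPP^T$ entrywise, (7) also yields

$$|H_{ab}|^2\lesssim(\Theta\Theta^T)_{ab}+\rho^{-2}.\tag{8}$$

(c) Take the diagonal of the identity
$$H=D+RZD+DZ^*R^*+S_zZHZ^*S_z^*.$$
The off-diagonal entries of $H$ that occur join two successors of $a$, so (5) and (8) bound them. The terms containing $R$ are bounded by (a) and (5). Thus $h_a=H_{aa}/\pi_a$ satisfies
$$h=P(1-\omega)h+e,\qquad|e_a|\lesssim\psi_a+(1+|\zeta|)/\rho.$$

If $wt_0$ exceeds a small constant, then $\langle h\rangle\le2\langle e\rangle/w\lesssim\langle e\rangle$, because $P$ is a contraction.

Otherwise let $\bar h$ be the mean of $h$. By (ii), $h-\bar h=\sum_{n<t_0}P^n(e-P\omega h)$ up to a negligible error. Hence $\langle h-\bar h\rangle\le t_0(\langle e\rangle+w\langle h\rangle)$ up to the same error. Also $|\bar h|\le C|\mathcal T_1|/m+C\langle h-\bar h\rangle$.

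In both cases $\langle h\rangle\lesssim\langle\psi\rangle+(1+|\zeta|)/\rho$. Iterating the equation $t_0$ times gives $|h_a|\le C\langle h\rangle+(\Theta|e|)_a$, which proves (c).

(d) By (c), (8) and (5), we now have $\eta_1\lesssim\eta$. Insert this in (7).

(e) Let $\partial$ be the backward sphere of $a$ of radius $n=\lfloor c'\log(1/\eta)\rfloor$, where $c'$ is a small constant. Write $\eta_2$ for any quantity of the form $e^{Cn}\eta$, so that $\eta_2\le\eta^{1/2}$. By (5), (a), (d) and the mirror image of (8), the following entries are $\lesssim\eta_2$:

- $R_{kk'}$ and $R_{ak}$, for $k,k'\in\partial$;
- $\tilde H_{kk'}$, for distinct $k,k'\in\partial$;
- $H_{au}$, for $u$ at backward distance at most $n$ from $a$.

Iterating $R=S_z+RZS_z$ therefore gives
$$\Big|(H\omega R)_{aa}-\sum_{k\in\partial}\alpha_kZ_k\,H_{a\cdot}\omega R_{\cdot k}\Big|\lesssim\eta_2,$$
where $|\alpha_kZ_k|^2\le CP^n_{ka}$ and $\alpha_k$ is free of the phases on $\partial$.

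Set $Z$ to zero on $\partial$, keeping $\omega$ fixed. By (4),
$$R^\circ_{\cdot\partial}=R_{\cdot\partial}(1+Z_\partial R_{\partial\partial})^{-1},$$
$$H^\circ_{a\cdot}-H_{a\cdot}=-R^\circ_{a\partial}Z_\partial H_{\partial\cdot}-(H_{a\partial}-R^\circ_{a\partial}Z_\partial H_{\partial\partial})(R^\circ_{\cdot\partial}Z_\partial)^*.$$
In the norm with weight $\omega$, the vector $R_{\cdot k}$ changes by $\lesssim\eta_2$ and $H_{a\cdot}$ changes by $\lesssim\eta_2w^{-1/2}$.

Now apply Hoeffding's inequality to the sum with $\circ$. By (3), the Gram matrix of the vectors $\alpha_kZ_k\omega^{1/2}R^\circ_{\cdot k}$ has norm $\lesssim\max_kP^n_{ka}+\eta_2$. Together with (b), this gives
$$|(H\omega R)_{aa}|^2\lesssim w^{-1}\big(\max_kP^n_{ka}+\eta_2\big).$$
By (ii), the bracket is at most $C\eta^{c_1}$. ∎

***4. Conservation laws.*** Let $\kappa=c_1/7$.

**Lemma 3.** *Take the state with $\omega\equiv w=T/\sqrt N$, and put $K(\zeta)=\sqrt{w/N}\,R$. W.h.p., $K$ is holomorphic for $|\zeta|\le T^{1-\kappa/11}$, and Lemma 2(a) and its mirror image hold there. Moreover, uniformly for bounded $\zeta$,*

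$$\begin{aligned}\|K(\zeta)\|_2^2&=1-\frac{2\,\mathrm{Re}\,\zeta+o(1)}T,&\|K(0)\|_4^4&=\frac{\mu+o(1)}{T^2},\\ \|K(\zeta)-K(0)\|_2&\le T^{-1+\kappa/10+o(1)},&\|K(0)\|^2&\le T^{-1-\kappa+o(1)}.\end{aligned}\tag{9}$$

*Proof.* Fix $\zeta$ and start from $Z=0$, where $\mathcal W'$ holds. Sweep repeatedly through the bonds. At bond $j$, halve $\omega_j$ by running a planar Brownian motion from $Z_j$ until it hits the circle of the new radius. The required state is reached after $O(N\log N)$ steps, and every intermediate configuration is a state. Stop as soon as $\mathcal W'$, a conclusion of Lemma 2, or a mirror image of one fails.

Consider a step before stopping. Let $d$ be the increment of $Z_j$ and $\sigma=\omega_j-\omega_j'$. Given the past,
$$\mathbb Ed^k=0\ \ (k\ge1),\qquad\mathbb E|d|^2=\sigma/\pi_j,\qquad|d|\le C.$$
Put $\theta=d/(1-dR_{jj})$, so that $\mathbb E\theta=0$. By (4),
$$R'=R+\theta R_{\cdot j}R_{j\cdot},\qquad H'=EHE^*,\qquad E=1+\theta R_{\cdot j}e_j^T.$$

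The entrywise conditions of $\mathcal W'$ survive this step. Indeed, $\Pi_{kj}\Pi_{jk'}\lesssim\Pi_{kk'}$, and (a), (d) and (5) give $|R_{aj}H_{ja}|\lesssim\eta$.

For the traces, put $y=\omega R_{\cdot j}$. Then $\mathcal T_p'=\mathrm{Tr}(H(\omega+\Delta))^p$, where
$$\Delta=E^*\omega'E-\omega=\theta ye_j^T+\bar\theta e_jy^*+\beta e_je_j^T,$$
$$\beta=|\theta|^2(R^*\omega'R)_{jj}-\sigma-2\sigma\,\mathrm{Re}(\theta R_{jj}).$$
Both $\theta$ and $\beta$ are bounded, with second moments $O(\sigma)$. By (3), the leading terms of $\mathbb E\beta$ cancel:

$$|\mathbb E\beta|\le C\sigma(|\tilde H_{jj}|+|R_{jj}|).\tag{10}$$

Let $H_k=H(\omega H)^{k-1}$, and put
$$A_k=e_j^TH_ke_j,\qquad B_k=e_j^TH_ky,\qquad C_k=y^*H_ky.$$
Eq. (3) gives $\mathcal H=VV^*-\pi$ with $V=\omega^{1/2}R\omega^{1/2}-\pi Z^*$. In particular $\mathcal H\ge-C$.

For $f=\omega^{1/2}R_{\cdot j}$, eq. (3) also gives $\|V^*f\|\le\|\omega^{1/2}\tilde H_{\cdot j}\|+C$. Hence $f^*|\mathcal H|f\lesssim1/w$. Combine this with $\|\mathcal H\|\le C\sqrt N$ and with (b), (c), (e). Writing $\eta'=\eta^{c_1}$, we obtain for $k\le3$
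$$|A_k|\lesssim\frac{N^{k/2}\eta'}{\sqrt N},\qquad|B_k|^2\lesssim\frac{N^k\eta'}m,\qquad|C_k|\lesssim\frac{N^{k/2}}\rho.$$
For $k=2,3$ we also have $|A_k|\lesssim N^{k/2}/m$.

A term of $\mathcal T_p'-\mathcal T_p$ containing $r$ factors $\Delta$ is a monomial of degree $r$ in $\theta,\bar\theta,\beta$, times $r$ factors of type $A$, $B$, $\bar B$ or $C$. There are at least as many $A$'s as $C$'s. Pairing each $C$ with an $A$ bounds their product by $\lesssim N^{p/2}(\eta'/m)^{r/2}$.

Thus the increment of $\mathcal T_p$ is $\lesssim N^{p/2}(\eta'/m)^{1/2}$, and its conditional variance is $\lesssim N^{p-1}\eta'$. For $p=2,3$, eq. (10) shows that its conditional mean is $\lesssim N^{p/2-1}\eta'$. For $p=1$ the mean is $A_1\mathbb E\beta$, which is
$$\lesssim w\big(\hat\psi_j+(1+|\zeta|)/\rho\big)^2 .$$
By (iv), these last terms sum over all steps to $\lesssim N^{1/2-c_0}+\sqrt N(1+|\zeta|)\eta$.

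Freedman's martingale inequality [20] now gives, w.h.p., up to and including the stopping step,

$$\begin{aligned}|\mathcal T_1-N(|z|^{-2}-1)|&\lesssim\sqrt N\big(\sqrt{\eta'}+(1+|\zeta|)\eta\big),\\ |\mathcal T_p-\mathrm{Tr}D^p|&\lesssim N^{p/2}\sqrt{\eta'}\qquad(p=2,3).\end{aligned}\tag{11}$$

The same holds for the mirror traces. Here $\mathrm{Tr}D^2=(\mu+o(1))N$ and $\mathrm{Tr}D^3=O(N)$. So $\mathcal W'$ still holds at the stopping step. Lemma 2 holds w.h.p. simultaneously for all the states, and therefore w.h.p. the process never stops. Since $\|R\|\le N$, a union bound over a net of mesh $N^{-10}$ and a Neumann series extend the bounds to all $\zeta$.

In the final state,
$$mKK^*-\mathcal H=w(\pi+RZ\pi+\pi Z^*R^*).$$
This matrix has Hilbert–Schmidt norm $O(\sqrt m)$ and trace $m(1+o(1/T))$. As $m=T\sqrt N$, the first line of (9) follows from (11). The bound on $\|K(0)\|$ follows from $\|\mathcal H\|^3\le|\mathcal T_3|+CN$. Finally, $\|K\|_2\le C$ on the whole disc, and Cauchy's estimate bounds $K(\zeta)-K(0)$. ∎

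***5. The Gaussian problem.*** Consider a sequence, with $T\to\infty$, of $n\times n$ matrix functions $K$ holomorphic on a disc centred at $0$. Put $\xi(\zeta)=\det(1-GK(\zeta))$. We call the sequence *admissible* if (9) holds locally uniformly, $n\le T^{O(1)}$, and $\xi$ has at most $T^{O(1)}$ zeros for every $G$.

For such a sequence, the two conditions on $K(0)$ hold at every $\zeta$. Moreover,

$$\mathrm{Tr}\,K(\zeta)K(\zeta')^*=1-(\zeta+\bar\zeta'+o(1))/T.\tag{12}$$

Indeed, up to $O(T^{-3/2})$ the left side equals $\|K(0)\|_2^2+f(\zeta)+\overline{f(\zeta')}$, where $f$ is holomorphic and $f(0)=0$. Eq. (9) determines $\mathrm{Re}f$, and hence $f$.

**Lemma 4.** *For admissible $K$, we have $\mathbb E|\xi(\zeta)|^{2l}=O(T^{l^2})$. The zeros of $\xi$, divided by $\sqrt\mu$, converge to $\mathrm{Gin}$ in distribution and with all moments.*

*Proof.* We first compute moments of $\xi$, using only (9). Let $K_i=K(v_i)$ for $i\le l$. Write each determinant as a Grassmann integral, average over $G$, and decouple the quartic term with an $l\times l$ standard complex Gaussian matrix $Q$. This gives
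$$\mathbb E\prod_{i\le l}|\xi(v_i)|^2=\mathbb E_Q\det(1+\mathsf X),\qquad\mathsf X_{ii'}=\sum_jQ_{ij}\bar Q_{i'j}K_j^*K_{i'}.$$
Put $Q=\sqrt Tq$, $u=\|q\|_2^2$, $\mathsf X_0=QQ^*\otimes K(0)^*K(0)\ge0$ and $\mathsf Y=\mathsf X-\mathsf X_0$. By (9) and (12),
$$\|\mathsf X_0\|\le uT^{-0.9\kappa},\qquad\|\mathsf Y\|_1\le uT^{\kappa/9},\qquad\|\mathsf Y\|_2\le uT^{-1/3},$$
$$\mathrm{Tr}\,\mathsf X_0-Tu=o(u),\qquad\mathrm{Tr}\,\mathsf Y=-\sum_{i,j}|q_{ij}|^2(v_i+\bar v_j)+o(u).$$

Since $x-\log(1+x)\ge x^2/(2+2x)$, we have
$$\log\det(1+\mathsf X_0)-\mathrm{Tr}\,\mathsf X_0\le-\frac{cu^2}{1+uT^{-0.9\kappa}}.$$
For fixed $q$, the left side tends to $-\frac\mu2\mathrm{Tr}(qq^*)^2$.

The remaining factor is $\det(1+\mathsf B)$, with $\mathsf B=(1+\mathsf X_0)^{-1}\mathsf Y$. It satisfies $\mathrm{Tr}\,\mathsf B=\mathrm{Tr}\,\mathsf Y+o(u^2)$ and $\|\mathsf B\|_2=o(u)$. For $u\le T^{\kappa/2}$ use $\log|\det(1+\mathsf B)|\le\mathrm{Re}\,\mathrm{Tr}\,\mathsf B+\frac12\|\mathsf B\|_2^2$. For larger $u$ use the bound $\|\mathsf B\|_1$ instead. In both cases $e^{-Tu}|\det(1+\mathsf X)|\le Ce^{-u}$. Dominated convergence gives, locally uniformly,

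$$T^{-l^2}\mathbb E\prod_i|\xi(v_i)|^2\to\Psi_l(v):=\int e^{-\sum|q_{ij}|^2(v_i+\bar v_j)-\frac\mu2\mathrm{Tr}(qq^*)^2}\frac{dq}{\pi^{l^2}}.\tag{13}$$

Next we condition on a zero $\zeta_1$. Normalize the null vector $y$ of $1-GK(\zeta_1)$ so that $x=K(\zeta_1)y$ is a unit vector. By Sard's theorem, the zeros are almost surely simple.

Apply the Kac–Rice formula to the pairs $(\zeta_1,[y])$. The Jacobian is $|\xi'(\zeta_1)|^2$. For a unit vector $\hat y$, the density of $(1-GK)\hat y$ at zero is $(\pi s)^{-n}e^{-1/s}$, with $s=\|K\hat y\|^2$. In polar coordinates this gives, for any observable $\mathcal O$,

$$\mathbb E\sum_{\zeta_1}\mathcal O=\frac1\pi\int d^2\zeta_1\int\nu(dy)\,\mathbb E\big[|\xi'(\zeta_1)|^2\mathcal O\,\big|\,Gx=y\big].\tag{14}$$

Here $\nu$ is the standard Gaussian measure on $\mathbb C^n$ multiplied by $\delta(\|K(\zeta_1)y\|^2-1)$.

The mass of $\nu$ is the density at $1$ of a weighted sum of independent exponential variables. This sum has mean $\|K\|_2^2$, variance $\|K\|_4^4$, and largest weight $o(1/T)$. After multiplication by $T$, its centred characteristic function tends to $e^{-\mu t^2/2}$ and is dominated by $C/(1+t^2)$. Fourier inversion gives
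$$\frac{\nu(\mathbb C^n)}{\pi T}\to\varrho(\zeta_1):=\frac{e^{-2(\mathrm{Re}\,\zeta_1)^2/\mu}}{\pi\sqrt{2\pi\mu}}.$$

Put $W(\zeta)=(K(\zeta)-K(\zeta_1))/(\zeta-\zeta_1)$. By (12) and the maximum principle, $\mathrm{Tr}\,K(\zeta_1)^*W=-(1+o(1))/T$. Call $y$ *good* if, throughout a slightly smaller disc,
$$|x^*Wy-\mathrm{Tr}\,K(\zeta_1)^*W|\le T^{-5/4},\qquad\|Wy\|\le\log T\,\max_\zeta\|W\|_2,\qquad\|K^*x\|\le\frac{\log T}T.$$
By the Hanson–Wright inequality and a fine net, a Gaussian $y$ violates these bounds, even with halved thresholds, with probability smaller than any power of $T$.

The same is true under $\nu$, even with the weight $1+\|y\|^2$. To see this, dilate a bad vector by $\sqrt t$, with $t\in[1-1/n,1]$. It still violates the halved bounds, because $n\ge cT^2$. The Gaussian measure of the dilated set is at least $1/(en)$ times the $\nu$-measure of the original set.

For fixed $x$, the quantity $\xi'(\zeta_1)$ is an affine function of $Gx$. Its conditional second moment in (14) is therefore at most $(1+\|y\|^2)\,\mathbb E|\xi'(\zeta_1)|^2$. So the probability of a zero with bad $y$ decays faster than any power of $T$. By (13) and the bound on the number of zeros, such zeros can be ignored in every moment below.

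For good $y$, write $G=yx^*+G'(1-xx^*)$ with $G'$ Gaussian. Factoring out $1-yx^*K$ gives
$$\xi(\zeta)=-(\zeta-\zeta_1)(x^*Wy)\,\tilde\xi(\zeta),\qquad\tilde\xi=\det(1-G'\tilde K),$$
$$\tilde K=K-\Big(x+\frac{(1-xx^*)Wy}{x^*Wy}\Big)x^*K.$$
The difference $\tilde K-K$ has rank one and norm at most $T^{-1+\kappa/10+o(1)}$. Hence $\tilde K$ is again admissible, and $|x^*Wy|=(1+o(1))/T$.

We claim that, for continuous compactly supported $f$ and locally uniformly in $v$,
$$T^{-l^2}\,\mathbb E\Big[\prod_{a\le l}|\xi(v_a)|^2\sum_{\zeta_1,\dots,\zeta_k\ \mathrm{distinct}}f(\zeta_1,\dots,\zeta_k)\Big]$$
$$\longrightarrow\ \int f\;\Psi_{k+l}(\zeta,v)\prod_i\varrho(\zeta_i)\prod_{i<j}|\zeta_i-\zeta_j|^2\prod_{i,a}|\zeta_i-v_a|^2\,d^{2k}\zeta .$$
For $k=0$ this is (13). For $k\ge1$, apply (14) to $\zeta_1$ and insert the factorization. The powers of $T$ combine to $T^{-l^2+1-2(l+1)}=T^{-(l+1)^2}$, so the claim reduces to the case $(k-1,l+1)$ for $\tilde K$. The convergence is uniform over good $(\zeta_1,y)$, since every selection of them gives an admissible sequence.

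With $l=0$, all factorial moment measures have limits that depend only on $\mu$. To identify them, take $K=n^{-1/2}(1+\zeta/T)^{-1}I$ with $T=\sqrt{\mu n}$. The points $\zeta_j/\sqrt\mu$ are then the eigenvalues of $G-\sqrt n$. Their correlation functions converge locally uniformly to those of $\mathrm{Gin}$ [4], a process determined by its moments. ∎

***6. Replacing the last sweep.*** From now on $w=T/\sqrt N$. Let $Z^0$ be the state of Lemma 3, with resolvent $R^0$. Obtain $Z^1$ from it by one more sweep, which takes $\omega$ to $0$. For $t\in[0,1]$, let $Z_a$ equal $Z^1_a$ with probability $t$ and $Z_a^0$ otherwise, independently for each $a$. Put
$$\mathcal Z=Z+\sqrt{(1-t)w/N}\,G,\qquad\xi_t(\zeta)=\frac{\det(1-S_z\mathcal Z)}{\det(1-S_zZ^0)},$$
and let $R$ refer to $\mathcal Z$. W.h.p., the zeros of $\xi_1$ in a fixed disc are the rescaled eigenvalues of the graph. Also $\xi_0=\det(1-GK)$ has at most $N$ zeros, so by Lemma 3 the function $K$ is w.h.p. admissible.

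Fix at most $T^5$ points $\zeta_i$ in a bounded set. Take independent standard complex Gaussian vectors $p_s,q_s$, for $s\le t_0$, and put
$$Y_i=\log|\xi_t(\zeta_i)|,\qquad Y_{is}=\sqrt{w/N}\,p_s^TR(\zeta_i)q_s.$$
Let $g(Y)$ be smooth and supported in $\{|Y_{is}|\le T^A\text{ for all }i,s\}$. Assume that $g$ and its derivatives of order at most three are bounded by $T^A$.

Let $\varphi$ be a smooth function with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\varphi_*$ be the product, over all $i,a,b$, of
$$\varphi\big(|R_{ab}(\zeta_i)|^2/(N^{c_0/4}\Pi_{ab})\big)$$
and of the same factors for $R^0$. The function $\Phi=g\varphi_*$ is smooth, because $\varphi_*$ vanishes near the poles.

**Lemma 5.** *If $\epsilon$ is small in terms of $A$, then $|\mathbb E_{t=1}\Phi-\mathbb E_{t=0}\Phi|\le N^{-c}$ for some $c>0$.*

*Proof.* In this proof $\lesssim$ also absorbs powers of $T$ that depend only on $A$, and $c>0$ does not depend on $\epsilon$. We allow one $Z_j$ to be replaced by a fixed convex combination of $Z_j^0$ and $Z_j^1$. The result is still a state.

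On the support of $\Phi$, eq. (5) implies $\mathcal W$. By the Paley–Zygmund inequality, w.h.p. $\max_s|p_s^TRq_s|\ge c\|R\|_2$. Thus $\|R\|_2^2\lesssim N/w$ on that support. Lemma 1 and its mirror image give
$$|R_{ab}|^2\lesssim(P\Theta)_{ab}+N^{-1}\min(\|R_{a\cdot}\|^2,\|R_{\cdot b}\|^2).$$
Summing over $a$ gives $\|R_{\cdot b}\|^2\lesssim1/w$, and hence $|R_{ab}|^2\lesssim\Pi_{ab}$. Lemma 3 gives the same bound for $R^0$.

So, w.h.p., $\varphi_*\equiv1$ near any point of the support of $\Phi$. The derivatives of $\Phi$ have polynomially bounded moments. We may therefore discard the exceptional events and all derivatives of $\varphi_*$.

Regard $g$ as a function of the holomorphic variables $\log\xi_t(\zeta_i)$ and $Y_{is}$, indexed by $\alpha$. Their derivatives $J^\alpha_{aj}$ with respect to $\mathcal Z_{ja}$ are $-R_{aj}$ and $\sqrt{w/N}(Rq_s)_a(p_s^TR)_j$. They satisfy

$$|J_{aj}|^2\lesssim\Pi_{aj},\qquad\Big|\frac{\partial J_{aj}}{\partial\mathcal Z_{kk}}\Big|\le|R_{ak}J_{kj}|+|J_{ak}R_{kj}|.\tag{15}$$

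The identity $R=S_z+S_z\mathcal ZR$ and the first bound of Lemma 1 give

$$\Big|J_{aj}-\sum_k(S_z)_{ak}Z_kJ_{kj}\Big|\lesssim P_{aj}^{1/2}+N^{-1/2}.\tag{16}$$

Define
$$u(a,j)=\mathbb E\,\frac{\partial^2\Phi}{\partial\mathcal Z_{ja}\,\partial\bar{\mathcal Z}_{ja}}=\sum_{\alpha,\beta}\mathbb E\big[\varphi_*\,g_{\alpha\bar\beta}\,J^\alpha_{aj}\bar J^\beta_{aj}\big],$$
where the second equality holds up to the discarded terms. Let $u^0(a,j)$ be the same quantity with $Z_j=Z_j^0$.

Insert (16) in both factors $J$. This gives a sum over pairs $k,l$ of successors of $a$. In the terms with $k=l$, we use $\pi_k|Z_k|^2=1+O(w)$ and $z=1+O(w)$.

For $k\ne l$, use $\mathbb E[Z_kf]=i\,\mathbb E[Z_k\,\partial_{\phi_k}f]$, where $\phi_k$ rotates $Z_k^0$ and $Z_k^1$ together. By (15), the derivative produces a factor bounded in terms of $\Pi_{kk}^{1/2}$ or $\Pi_{lk}^{1/2}$. Both are $\lesssim N^{-c_0/2}$ by (5). Hence
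$$\Big|\frac{u^0(a,j)}{\pi_a}-\sum_kP_{ak}\frac{u^0(k,j)}{\pi_k}\Big|\lesssim N^{-c}\Pi_{aj}+P_{aj}.$$
Iterate this $t_0$ times from $a=j$. Using (ii) and $(\Theta\Pi)_{jj}\lesssim\psi_j^2+1/m$, we get

$$\Big|\frac{u^0(j,j)}{\pi_j}-\frac1N\sum_ku(k,j)\Big|\lesssim\frac{N^{-c}}m+\psi_j^2.\tag{17}$$

In the sum we have replaced $u^0$ by $u$. By (15), integrating along the segment from $Z_j^0$ to $Z_j^1$ changes the $k$th term by $\lesssim N^{-c}\Pi_{kj}$, so this is allowed.

Finally,
$$\frac d{dt}\mathbb E\Phi=\sum_j\mathbb E\big[\Phi|_{Z_j=Z_j^1}-\Phi|_{Z_j=Z_j^0}\big]-\frac wN\sum_{j,k}u(k,j).$$
The increment $d=Z_j^1-Z_j^0$ has conditional moments $\mathbb Ed=\mathbb Ed^2=0$, $\mathbb E|d|^2=w/\pi_j$ and $\mathbb E|d|^3\le Cw$. By Taylor's formula, the $j$th term equals $wu^0(j,j)/\pi_j$ up to an error $\lesssim w\Pi_{jj}^{3/2}$. By (17) and (iv), the derivative is $\lesssim N^{-c}+w\sum_j\psi_j^2\lesssim N^{-c}$. For small $\epsilon$, the powers of $T$ only reduce $c$. ∎

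***7. From determinants to eigenvalues.*** Let $f$ be real, smooth and supported in a disc $\mathbb D$ centred at $0$. The sum of $f$ over the zeros of $\xi_t$ is
$$I_t=\frac1{2\pi}\int\Delta f\,\log|\xi_t|\,d^2\zeta.$$
Let $\zeta_0=0$, and take $n=\lceil T^4\rceil$ independent uniform points $\zeta_i$ in $2\mathbb D$. Put
$$\hat I_t=\frac{|2\mathbb D|}{2\pi n}\sum_{i=1}^n\Delta f(\zeta_i)Y_i.$$
Fix a large number $L$.

We first check the cutoffs at $t=0$, conditionally on $Z^0$. By Lemma 4 and subharmonicity, $\sup_{3\mathbb D}|\xi_0|\le T$ with probability $1-o(1)$. Averaging over $G\mapsto e^{i\phi}G$ and using Jensen's formula gives $\mathbb E\log|\xi_0(0)|\ge0$, while $\mathbb E\log^+|\xi_0(0)|\le C\log T$. So, outside probability $C/L+o(1)$, we also have $|\xi_0(0)|\ge T^{-L}$, and there are at most $L$ zeros in $3\mathbb D$. Here $C$ does not depend on $L$ or $\epsilon$.

With probability $1-o(1)$, the random points avoid the $T^{-3}$-neighbourhoods of these zeros. Dividing out the zeros and applying Harnack's inequality then gives
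$$T^{-CL}\le|\xi_0(\zeta_i)|\le T\qquad\text{for all }i.$$

To bound $R$, use
$$R_{ab}-R^0_{ab}=\sqrt{w/N}\,R^0_{a\cdot}(1-GK)^{-1}GR^0_{\cdot b}.$$
Let $K'$ be $K$ plus the multiple of $R^0_{\cdot b}R^0_{a\cdot}$ of norm $T^{-2}$. It still satisfies (9). The rank-one determinant formula gives
$$|\xi_0|\,|R_{ab}-R_{ab}^0|\le CT^2m^{-1/2}\,|\xi_0-\det(1-GK')|.$$
By (13), the left side has $L^{2l}$ norm at most $C_lT^{2+l/2}m^{-1/2}$.

The case $l=1$ and Markov's inequality give $|Y_{is}|\le T^{A'}$ for all $i,s$, with $A'=A'(L)$. The case $l=\lceil20/c_0\rceil$ and a union bound give $\varphi_*=1$, provided $\epsilon$ is small in terms of $L$. Both conclusions fail with additional probability $o(1)$.

Now put
$$g_0=\prod_i\varphi(Y_i^2/T^2)\prod_{i,s}\varphi(|Y_{is}|^2/T^{2A'}).$$
We have shown that $\mathbb E[g_0\varphi_*]\ge1-C/L-o(1)$ at $t=0$. Apply Lemma 5, conditionally on the points, to $g_0$ and to $e^{i\hat I_t}g_0$. It follows that
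$$|\mathbb Ee^{i\hat I_1}-\mathbb Ee^{i\hat I_0}|\le C/L+o(1).$$
It also follows that, for both $t=0$ and $t=1$, all $|Y_i|\le2T$ outside probability $C/L+o(1)$.

It remains to compare $\hat I_t$ with $I_t$. Let $h=\log|\xi_t|$, which is subharmonic and w.h.p. at most $N^2$. Outside probability $C/L+o(1)$, the set $\{h>2T\}\cap2\mathbb D$ has area at most $T^{-2}$, since otherwise a sample point would hit it.

We use an argument of Domar [21]. If $h(\zeta)\ge4T$, the sub-mean inequality gives a point within distance $T^{-1/2}$ at which $h\ge T\,h(\zeta)$. Starting in $\frac32\mathbb D$, this would exceed $N^2$ after $O(1/\epsilon)$ repetitions. Hence $h\le4T$ on $\frac32\mathbb D$.

Together with $h(0)\ge-2T$, the Riesz representation gives $\|h\|_{L^2(\mathbb D)}\le CT$. For any such $h$, the variance of $\hat I_t-I_t$ over the sample points is $O(T^{-2})$. Therefore
$$\limsup_{N\to\infty}|\mathbb Ee^{iI_1}-\mathbb Ee^{iI_0}|\le C/L.$$
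By Lemmas 3 and 4, $\mathbb Ee^{iI_0}$ tends to the corresponding expectation for $\sqrt\mu\,\mathrm{Gin}$, for every small $\epsilon$. The law of $I_1$ does not depend on $L$ or $\epsilon$, up to events of vanishing probability. Letting $L\to\infty$ proves (2). ∎

To conclude, under (i)–(iv) the whole local eigenvalue process at the edge of an open quantum graph is that of the Ginibre ensemble. The parameter $\mu$, which arose in [3] as the weight of an encounter of periodic orbits, appears here as the squared norm of the non-unitarity defect, a quantity almost conserved as the phases are revealed. Graphs with short cycles or slowly closing gaps remain outside the proof, as do graphs whose opposite bonds have dependent phases.
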